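\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\pt}{\partial}
\newcommand{\N}{\nabla}
\newcommand{\br}{\bar\rho}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Stability of the planar liquid--vapor interface]{Asymptotic stability and capillary wave asymptotics of the planar liquid--vapor interface for the compressible Navier--Stokes--Korteweg equations}
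\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compressible Navier--Stokes--Korteweg equations in $\R^d$ $(d\ge2)$ with a pressure of van der Waals type, near the planar diffuse interface that joins the two Maxwell states. We prove that this interface is nonlinearly asymptotically stable. There is no spectral hypothesis and no restriction on the size of the density jump, the viscosity or the capillarity. Small localized perturbations decay in the energy norm at the optimal rate $t^{-d/4}$. For $d=2,3$ we also find the leading term of the solution. It is an explicit capillary wave, with frequency of order $|\xi|^{3/2}$ and damping of order $|\xi|^{7/4}$, whose amplitude is fixed by the total momentum. If that momentum is nonzero, the $L^2$ norm of the density perturbation behaves like $t^{-2/7}$ for $d=3$ and grows like $\sqrt{\log t}$ for $d=2$. Global existence and stability hold even if the sound speed vanishes in either phase.
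\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Navier--Stokes--Korteweg system and its planar interface}
We are concerned with the long-time behavior of two-phase solutions of
\begin{equation}\label{NSK}
\left\{
\begin{aligned}
&\pt_t\rho+\dv(\rho u)=0,&&t>0,\ x\in\R^d,\\
&\pt_t(\rho u)+\dv(\rho u\otimes u)+\N P(\rho)=\cL u+\dv\mathcal K(\rho),&&t>0,\ x\in\R^d,\\
&(\rho,u)|_{t=0}=(\rho_0,u_0),&&x\in\R^d.
\end{aligned}\right.
\end{equation}
Here $\rho$ is the density, $u$ is the velocity, and
\[
\cL=\mu\Delta+(\lambda+\mu)\N\dv,\qquad
\mathcal K(\rho)=\frac\kappa2(\Delta\rho^2-|\N\rho|^2)\mathrm{Id}-\kappa\N\rho\otimes\N\rho,
\]
so that $\dv\mathcal K(\rho)=\kappa\rho\N\Delta\rho$. The constants $\mu$, $\nu:=\lambda+2\mu$ and $\kappa$ are positive.

The pressure $P$ is smooth on an open interval $J\subset(0,\infty)$. We always assume that it has a pair of \emph{Maxwell states}: there are $\rho_-<\rho_+$ in $J$ such that
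\[
W(\rho):=\rho\int_{\rho_-}^{\rho}\frac{P(r)-P(\rho_-)}{r^2}\,dr
\]
is positive on $J\setminus\{\rho_-,\rho_+\}$ and has zeros of finite order at $\rho_\pm$. Then $P(\rho_-)=P(\rho_+)$ and $P'=\rho W''$. The van der Waals law satisfies this assumption, with $P'(\rho_\pm)>0$, at every subcritical temperature.

We can write $W=\frac\kappa2g^2$, with $g\in C^\infty(J)$ and $g>0$ on $(\rho_-,\rho_+)$. Fix a solution $\br=\br(z)$ of
\[
\br_z=g(\br),\qquad \br(\pm\infty)=\rho_\pm .
\]
Then $(\br(x_d),0)$ is a stationary solution of \eqref{NSK}. It is the van der Waals interface between vapor and liquid, and its surface tension is $\sigma:=\kappa\int_\R\br_z^2\,dz$.

\subsection{Known results}
System \eqref{NSK} goes back to van der Waals and Korteweg; see Dunn--Serrin \cite{DS}. It was designed to describe phase boundaries, but its global theory in $\R^d$ mostly concerns a single phase. Near a constant state $\rho_*$ with $P'(\rho_*)>0$, global solutions were constructed by Hattori--Li \cite{HL} and Danchin--Desjardins \cite{DD}. The degenerate case $P'(\rho_*)=0$, which is motivated by non-monotone pressure laws, was treated by Chikami--Kobayashi \cite{CK} and Kobayashi--Tsuda \cite{KT}. In that case Kobayashi--Nakasato \cite{KN} proved analyticity, decay estimates and a first order asymptotic formula for $d\ge3$. Their paper is our starting point: we ask for global existence, decay and first order asymptotics when both phases are present. For large solutions with special density-dependent coefficients, see Huang--Meng--Zhang \cite{HMZ}.

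Phase boundary profiles with viscosity and capillarity were studied by Slemrod \cite{Sl}. Zumbrun \cite{Zu} analyzed their stability for a one-dimensional model in Lagrangian coordinates. For the inviscid system, Benzoni-Gavage \cite{Be} proved weak spectral stability of diffuse interfaces, and Benzoni-Gavage--Danchin--Descombes--Jamet \cite{BDDJ} studied their orbital stability in one dimension. The closest result to ours is due to Giga--Kajiwara--Tsuda \cite{GKT}. They prove that non-degenerate, energetically stable equilibria of \eqref{NSK}, including two-phase ones, are exponentially stable in bounded domains and periodic cells. Their proof uses a spectral gap. In $\R^d$ there is no gap: sound waves, shear waves and deformations of the interface all contribute spectrum that reaches the origin. To our knowledge, the nonlinear stability of $\br$ in $\R^d$, $d\ge2$, had not been established.

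Two neighboring problems should be mentioned. Planar Cahn--Hilliard fronts, which have the same profile but no inertia, were treated by Korvola--Kupiainen--Taskinen \cite{KKT} and Howard \cite{Ho}. For incompressible fluids with a sharp interface, surface tension and gravity, Saito--Shibata \cite{SS} and Saito \cite{Sa} derived linear decay estimates by expanding the roots of the Lopatinski\u{\i} determinant.

\subsection{Function spaces}
We write $x=(x',x_d)\in\R^n\times\R$ with $n=d-1$. A prime on a vector denotes its horizontal part, and $\wh f(\xi,\cdot)$ is the unitary Fourier transform in $x'$ only. On the line we use the norm $\|f\|_{\ul}:=\sup_{y}\|f\|_{L^2(y,y+1)}$. We fix an integer $N\ge d/2+7$ and a compact interval $J_0\subset J$ whose interior contains $[\rho_-,\rho_+]$.

\begin{dfn}
A solution of \eqref{NSK} on $[0,T]$ is a pair satisfying \eqref{NSK} such that $\rho$ takes values in a compact subset of $J$ and
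\[
(\rho-\br,u)\in C([0,T];H^{N+1}\times H^N)\cap L^2(0,T;H^{N+2}\times H^{N+1}).
\]
For a solution we set
\[
v:=\N\rho-g(\rho)e_d,\qquad \cE(t):=\|(v,u)(t)\|_{H^N}.
\]
\end{dfn}
The field $v$ vanishes on all translates of $\br$. It comes from the familiar completion of the square \cite{Bo}: $\frac\kappa2|v|^2=\frac\kappa2|\N\rho|^2+W(\rho)-\kappa g(\rho)\pt_d\rho$, where $\kappa g(\rho)\pt_d\rho$ has integral $\sigma$ on every vertical line. Thus $\frac\kappa2\|v\|_{L^2}^2$ is the free energy in excess of that of the flat interface.

\section{Main results}

\subsection{Main result I: Stability and time-decay}
\begin{thm}[Global existence and stability]\label{thm1}
Let $d\ge1$. There are $\ve_0,C>0$ with the following property. If $(\rho_0-\br,u_0)\in H^{N+1}\times H^N$, $\rho_0$ takes values in $J_0$, and $\cE(0)\le\ve_0$, then \eqref{NSK} has a unique global solution. Its density takes values in $J_0$, and $\cE(t)\le C\cE(0)$ for all $t\ge0$.
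\end{thm}

For small $\ve_0$ the level set $\{\rho(t,\cdot)=\br(0)\}$ is a graph $\{x_d=h(t,x')\}$; see Section \ref{flat}. We call $h$ the \emph{height} of the interface. When $u_0\in L^1$, we denote the total momentum by
\[
M=(M',M_d):=\int_{\R^d}\rho_0u_0\,dx.
\]

\begin{thm}[Decay estimates]\label{thm2}
Let $d\ge2$ and $P'(\rho_\pm)>0$. If
\[
\ve:=\|\rho_0-\br\|_{H^{N+1}\cap W^{2,1}}+\|u_0\|_{H^N\cap W^{1,1}}
\]
is sufficiently small, then the solution of Theorem \ref{thm1} satisfies
\begin{align}
\cE(t)+\|\N' h(t)\|_{L^2\cap L^\infty}+\|\rho(t)-\br(x_d-h(t,x'))\|_{L^2\cap L^\infty}&\le C\ve(1+t)^{-d/4},\label{dec1}\\
\|h(t)\|_{L^\infty}+\|\rho(t)-\br\|_{L^\infty}&\le C\ve(1+t)^{-\alpha_d},\label{dec2}
\end{align}
where $\alpha_2=2/7$ and $\alpha_d=d/4$ for $d\ge3$. The rate in \eqref{dec1} is optimal: if $M'\neq0$, then
\begin{equation}\label{low}
\liminf_{t\to\infty}t^{d/4}\|u(t)\|_{L^2}>0.
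\end{equation}
\end{thm}

\noindent{\bf Comments on Theorems \ref{thm1} and \ref{thm2}.}
\begin{enumerate}
\item (\emph{Generality}) The profile crosses the whole region between $\rho_-$ and $\rho_+$ in which $P'<0$ and constant states are unstable. The ratio $\rho_+/\rho_-$ is arbitrary, and no relation between $\nu$ and $\kappa$ is needed. The perturbation may carry mass and momentum.
\item (\emph{Zero sound speed}) Theorem \ref{thm1} allows $P'(\rho_-)=0$ or $P'(\rho_+)=0$. It also allows large displacements of the interface, provided their slope is small. The decay estimates do use $P'(\rho_\pm)>0$. We do not claim that the index $N$ or the rate in \eqref{dec2} is optimal.
\item (\emph{Method}) The pair $(v,u)$ solves a parabolic system, so the energy controls all higher norms. Decay therefore has to be proved only in the energy norm. This is done with multipliers and explicit test functions, without an Evans function. For $d=2$ the quadratic terms are critical, and we use the fact that capillary waves are damped faster than waves in the bulk.
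\end{enumerate}

\subsection{Main result II: Asymptotic behavior of the interface}
Set
\[
\rho_s=\rho_++\rho_-,\qquad c_0=\sqrt{\frac{\sigma}{\rho_s}},\qquad
\beta=\frac{\sqrt{2\mu c_0}}{\rho_s(\rho_+^{-1/2}+\rho_-^{-1/2})},\qquad
\theta=\frac{\sqrt{\rho_+}-\sqrt{\rho_-}}{\sqrt{\rho_+}+\sqrt{\rho_-}},
\]
and define the asymptotic profile $h_*(t,x')$ by
\begin{equation}\label{prof}
\wh h_*(t,\xi)=\frac{M_d+i\theta M'\cdot\xi/|\xi|}{(2\pi)^{n/2}\sqrt{\sigma\rho_s|\xi|}}\;
e^{-\beta|\xi|^{7/4}t}\sin\big(c_0|\xi|^{3/2}t-\beta|\xi|^{7/4}t\big).
\end{equation}

\begin{thm}[Asymptotic behavior]\label{thm3}
Under the assumptions of Theorem \ref{thm2}, as $t\to\infty$,
\begin{equation}\label{asy}
\|h(t)-h_*(t)\|_{L^2(\R^n)}+\|\rho(t)-\br+h_*(t)\br_z\|_{L^2(\R^d)}=
\begin{cases}o(\sqrt{\log t}),&d=2,\\ o(t^{-2/7}),&d=3.\end{cases}
\end{equation}
Consequently,
\begin{align}
\lim_{t\to\infty}\frac{\|\rho(t)-\br\|_{L^2}^2}{\log t}&=\frac{M_2^2+\theta^2M_1^2}{21\pi\kappa\rho_s}&&(d=2),\label{lim2}\\
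\lim_{t\to\infty}t^{4/7}\|\rho(t)-\br\|_{L^2}^2&=\frac{\Gamma(11/7)}{4\pi\kappa\rho_s(2\beta)^{4/7}}\Big(M_3^2+\frac{\theta^2}2|M'|^2\Big)&&(d=3).\label{lim3}
\end{align}
\end{thm}

In the plane, therefore, the density perturbation tends to zero uniformly, while its $L^2$ norm is unbounded whenever $M\ne0$. The frequency $c_0|\xi|^{3/2}$ is Kelvin's law for capillary waves. The damping $\beta|\xi|^{7/4}$ is the boundary layer damping computed by Harrison \cite{Ha} for two immiscible incompressible fluids. Theorem \ref{thm3} shows that these classical laws govern the nonlinear compressible flow with phase change, at fixed interface thickness.

Section \ref{pre} collects preliminary estimates, and Section \ref{lin} treats the linearized problem. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{glo}, \ref{dec} and \ref{asym}. The appendix contains an estimate for a heat equation.

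\medskip\noindent{\bf Notation.} The constants $C,c>0$, and those implicit in $\les$, $\simeq$ and $O(\cdot)$, do not depend on time or frequency. We write $\jt=1+t$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and inner product of $L^2$. A dot denotes a time derivative.

\section{Preliminaries}\label{pre}

\subsection{Decompositions along the profile}
Suppose that $P'(\rho_\pm)>0$. Then $g'(\rho_+)<0<g'(\rho_-)$, so all derivatives of $\br$ decay exponentially. The operator $D:=\pt_z-g'(\br)$ satisfies
\[
D\br_z=0,\qquad \kappa D^*D=-\kappa\pt_z^2+W''(\br).
\]
It has the right inverse $D^{-1}f(z):=\int_0^z\frac{\br_z(z)}{\br_z(y)}f(y)\,dy$, whose kernel is bounded by $Ce^{-c|z-y|}$. We decompose $a\in H^1(\R)$ in two ways:
\begin{equation}\label{split}
a=b-h\br_z=a_\perp-\eta\br_z,\qquad b(0)=0,\quad \langle a_\perp,\br_z\rangle=0,\quad h,\eta\in\mathbb C.
\end{equation}

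\begin{lem}\label{lemD}
We have $\|a_\perp\|_{H^1}\les\|b\|_{H^1}\les\|Da\|$ and $|h-\eta|\les\|b\|_\ul$. If $a\in H^2$, then also $\|b\|_{L^\infty}\les\|D^*Da\|_{L^2+L^\infty}$.
\end{lem}
\begin{proof}
Use the kernel bound and the identities $b=D^{-1}Da$, $a_\perp=b_\perp$, $(h-\eta)\|\br_z\|^2=\langle b,\br_z\rangle$ and $Da=(D^{-1})^*D^*Da$.
\end{proof}

\subsection{A parabolic estimate}
\begin{lem}\label{par}
Let $r(t,x)$ be positive, with $r$, $1/r$, $\N r$ and $\pt_tr$ bounded. Let the vector fields $q,y\in L^2_tH^1(\R^d)$ solve
\[
\pt_tq+r\N\dv y=f_1,\qquad \pt_ty-r^{-1}\cL y-\kappa\N\dv q=f_2
\]
with $f_1,f_2\in L^2_tH^{-1}$. For small $\delta>0$, the quantity $\mathcal F=\int(\kappa|q|^2+r|y|^2+\delta q\cdot y)\,dx$ is equivalent to $\|(q,y)\|^2$, and
\[
\dot{\mathcal F}+c\|(q,y)\|_{H^1}^2\le C\big(\|(q,y)\|^2+\|\operatorname{curl}q\|^2+\|(f_1,f_2)\|_{H^{-1}}^2\big).
\]
The constants depend on the bounds for $r$.
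\end{lem}
\begin{proof}
Put $\mathcal R=(\|(q,y)\|+\|(f_1,f_2)\|_{H^{-1}})\|(q,y)\|_{H^1}$. Integrating by parts, and noting that the terms $\kappa\int r\dv q\dv y$ cancel, we get
\begin{align*}
\frac d{dt}\int(\kappa|q|^2+r|y|^2)&\le-2\min(\mu,\nu)\|\N y\|^2+C\mathcal R,\\
\frac d{dt}\int q\cdot y&\le-\kappa\|\dv q\|^2+C\|\N y\|\|(q,y)\|_{H^1}+C\mathcal R.
\end{align*}
Since $\|\N q\|\les\|\dv q\|+\|\operatorname{curl}q\|$, Young's inequality gives the claim.
\end{proof}

We shall also use the elementary inequality
\begin{equation}\label{conv}
\int_0^t\langle t-\tau\rangle^{-\alpha_1}\langle\tau\rangle^{-\alpha_2}d\tau\les\jt^{-\alpha_1}\qquad(0\le\alpha_1\le\alpha_2,\ \alpha_2>1).
\end{equation}

\section{Linear analysis}\label{lin}
In this section $d\ge2$ and $P'(\rho_\pm)>0$. Fix $\xi\in\R^n\setminus\{0\}$ and put $k=|\xi|$, $\omega=\xi/k$. Functions depend on $z\in\R$, and $\N=(i\xi,\pt_z)$. The linearization of \eqref{NSK} at $(\br,0)$ is
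\begin{equation}\label{L}
\dot a=-\dv(\br u),\qquad \br\dot u=\cL u-\br\N w,\qquad w=\cH a,\quad\cH:=\kappa(D^*D+k^2).
\end{equation}
We write it as $\dot U=AU$ for $U=(a,u)$ in the space $X=H^1\times L^2$, with the norm
\[
\|U\|_X^2=\langle\cH a,a\rangle+\langle\br u,u\rangle .
\]
The quantities $b,a_\perp,\eta,w$ are regarded as linear functions of $U$. By Lemma \ref{lemD},
\[
\|a_\perp\|_{H^1}+\|b\|_{H^1}+k|\eta|\les\langle\cH a,a\rangle^{1/2}.
\]

On $\operatorname{Dom}A=H^3\times H^2$ we have
\begin{equation}\label{diss}
\re\langle AU,U\rangle_X=\langle\cL u,u\rangle\le-\min(\mu,\nu)\|\N u\|^2.
\end{equation}
The operator $1-A$ is onto. Indeed, after eliminating $a$, the Lax--Milgram lemma gives a weak solution with $u\in H^1$ and $\dv(\br u)\in H^1$, hence $u_d\in H^2$. The vertical momentum equation then gives $w\in H^1$, and the horizontal one gives $u'\in H^2$. Thus $A$ generates a contraction semigroup $S(t)$. Integration by parts shows that $A^*=\mathcal JA\mathcal J$, where $\mathcal J(a,u)=(a,-u)$. The computations below are made for data in $\operatorname{Dom}A^2$ and extend by density.

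The first equation of \eqref{L} reads $\dot a=-u_d(0)\br_z-\br\dv u-\br_z(u_d-u_d(0))$. Since $|u_d(z)-u_d(0)|\le|z|^{1/2}\|\N u\|$ and $k^{1/2}\|u\|_{L^\infty}\les\|\N u\|$, we obtain for $k\le1$
\begin{gather}
\|\dot a_\perp\|+|\dot\eta-u_d(0)|+k^{1/2}|\dot\eta|\les\|\N u\|,\label{kin1}\\
\dv u=-\dot a_\perp/\br+\ell,\qquad \ell:=\br_z(\dot\eta-u_d)/\br,\qquad\|\ell\|_{W^{1,1}\cap H^1}\les\|\N u\|.\label{kin2}
\end{gather}

\subsection{Estimates in the energy space}
The first estimate uses a compensating functional in the spirit of Shizuta--Kawashima \cite{SK}.

\begin{prop}\label{p1}
For all $k>0$ we have $\|S(t)\|_{X\to X}\les e^{-ck^2t}$.
\end{prop}
\begin{proof}
We first construct a linear map $\cB$ such that, along solutions,
\begin{equation}\label{bog}
\dv(\br\cB a)=a,\qquad k\|\N\cB a\|\les\langle\cH a,a\rangle^{1/2},\qquad k\|\cB\dot a\|\les\|\N u\|.
\end{equation}
For $k\ge1$ take $\cB a=\cB_0a:=(-i\omega a/(k\br),0)$. For $k<1$ let $\chi_0(y)=e^{-y^2}$. The field $\psi=(i\omega\chi_0'(kz),\chi_0(kz))$ is divergence free, and we take
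\[
\cB a=-\eta\psi+\cB_0\big(a_\perp+\eta\br_z(\chi_0(kz)-1)\big).
\]
Then $\dv(\br\cB a)=a$, $\|\N\cB a\|\les|\eta|+k^{-1}\|a_\perp\|_{H^1}$ and $\|\cB a\|\les k^{-1/2}|\eta|+k^{-1}\|a_\perp\|$. With \eqref{kin1}, this proves \eqref{bog}.

The functional $I=k^2\re\langle\br u,\cB a\rangle$ satisfies $|I|\les\|U\|_X^2$ and
\[
\dot I=k^2\langle\cH a,a\rangle+k^2\re\big(\langle\cL u,\cB a\rangle+\langle\br u,\cB\dot a\rangle\big)
\ge\tfrac12k^2\langle\cH a,a\rangle-C\|\N u\|^2 .
\]
By \eqref{diss} and $k\|u\|\le\|\N u\|$, we have $\frac d{dt}(\|U\|_X^2-\delta I)\le-ck^2\|U\|_X^2$ for a small fixed $\delta$.
\end{proof}

From now on $k\le1$. The next estimate is of Katznelson--Tzafriri type (compare \cite{BCT}). We prove it directly.

\begin{prop}\label{p2}
We have $\|S(t)A(1-A)^{-1}\|_{X\to X}\les\jt^{-1/2}e^{-ck^2t}$.
\end{prop}
\begin{proof}
Let $U$ be a solution and put $y=(1-\pt_z^2)^{-1}a_\perp$. Then
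\[
\langle\cH a,a\rangle=\sigma k^2|\eta|^2+\langle w,y\rangle+\langle w_z,y_z\rangle,\qquad|\langle w,y\rangle|\les\|a_\perp\|^2+k^2|\eta|^2 .
\]
The vertical momentum equation gives
\[
\langle w_z,y_z\rangle=-\frac d{dt}\langle u_d,y_z\rangle-\langle\pt_zu_d,\dot y\rangle+\langle(\cL u)_d,y_z/\br\rangle.
\]
By \eqref{kin1}, the last two terms are $O(\|\N u\|^2+\|a_\perp\|^2)$. Using \eqref{diss}, we find
\[
\int_0^T\langle\cH a,a\rangle\,dt\les\|U(0)\|_X^2+\int_0^T\big(\|a_\perp\|^2+k^2|\eta|^2\big)dt.
\]
Apply this to the solution $\dot U$. By \eqref{kin1} and \eqref{diss},
\[
\int_0^\infty\langle\cH\dot a,\dot a\rangle\,dt\les\|AU(0)\|_X^2+\|U(0)\|_X^2 .
\]
The identity
\[
\frac d{dt}\langle\br\dot u,u\rangle=\langle\br\dot u,\dot u\rangle-\langle\cH\dot a,\dot a\rangle+\langle\cL\dot u,u\rangle,
\]
together with \eqref{diss} for $U$ and $\dot U$, gives the same bound for $\int_0^\infty\|\dot u\|^2dt$. Since $\|\dot U(t)\|_X$ is nonincreasing, it follows that $\jt\|\dot U(t)\|_X^2\les\|(1-A)U(0)\|_X^2$. Finally, write $S(t)=S(t/2)S(t/2)$ and use Proposition \ref{p1}.
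\end{proof}

\begin{lem}\label{stat}
Let $0<\delta\le1$ and $U\in\operatorname{Dom}A$. If $\|U\|_X\le1$ and $\|AU\|_X+k\|U\|_X\le\delta$, then
\[
\|\N u\|+\|w_z\|+\|(w,u_d,b)\|_{L^\infty}\les\delta^{1/2},\qquad\|u\|_{L^\infty}\les\delta^{1/4}.
\]
\end{lem}
\begin{proof}
Write $AU=(\dot a,\dot u)$. By \eqref{diss}, $\|\N u\|\les\delta^{1/2}$ and $k\|\N u\|\les\delta$. The first of these bounds gives the estimate for $\|u\|_{L^\infty}$. Next,
\[
\pt_zu_d=\dv u-i\xi\cdot u',\qquad
\br w_z=-\br\dot u_d+\nu\pt_z\dv u-\mu(i\xi\cdot\pt_zu'+k^2u_d).
\]
Since $\|\dot a_\perp\|_{H^1}\les\delta$, \eqref{kin2} shows that each of $f=u_d$ and $f=w$ satisfies
\[
f_z=O_{L^2}(\delta)+O_{L^1\cap L^2}(\delta^{1/2}).
\]
Also $\|f\|\les\|f\|_{H^{-1}}+\|f_z\|\les1$. Hence $\|f\|_{L^\infty}^2\le2\int|ff_z|\les\delta+\delta^{1/2}\|f\|_{L^\infty}$, which bounds $u_d$ and $w$. The bound for $b$ follows from Lemma \ref{lemD}, because $\kappa D^*Da=w-\kappa k^2a$ and $k^2\|a\|\les\delta$.
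\end{proof}

We split the semigroup as
\begin{equation}\label{S1}
S(t)=S_1(t)-S(t)A(1-A)^{-1},\qquad S_1(t):=S(t)(1-A)^{-1}.
\end{equation}
By Propositions \ref{p1} and \ref{p2}, Lemma \ref{stat} applies to $S_1(t)U/(Ce^{-ck^2t}\|U\|_X)$ with $\delta=\jt^{-1/2}$. Therefore
\begin{equation}\label{ul}
\|b(S(t)U)\|_\ul\les\jt^{-1/4}e^{-ck^2t}\|U\|_X,\qquad\|u(S(t)U)\|_\ul\les\jt^{-1/8}\|U\|_X.
\end{equation}
Define the seminorm $\cD(U):=\|\N u\|+k\|U\|_X+k^{1/2}\|b\|_\ul$. By \eqref{diss}, Proposition \ref{p1} and \eqref{ul},
\begin{equation}\label{D2}
\int_0^\infty\cD(S(t)U)^2dt\les\|U\|_X^2 .
\end{equation}

\subsection{Integrable data and data in divergence form}
\begin{dfn}
We say that $G\in X$ has size $K$ if one of the following holds:
\begin{enumerate}
\item[(I)] $\|G\|_X+\|G\|_{L^1}\le K$;
\item[(II)] $G=(\pt_zf,\br^{-1}\dv F)$, where $\|f\|_{H^2}+\|F\|_{H^1}\le K$.
\end{enumerate}
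\end{dfn}

\begin{prop}\label{p3}
If $G$ has size $K$, then
\[
\|S(t)G\|_X\les K\jt^{-1/4}e^{-ck^2t},\qquad\int_0^t\cD(S(\tau)G)\,d\tau\les K\jt^{1/4}.
\]
\end{prop}
\begin{proof}
The second estimate follows from the first, by \eqref{D2} and the Cauchy--Schwarz inequality on dyadic time intervals. We prove the first.

\emph{Step 1: duality.} Write $G=(G_1,G_2)$. Let $\|\Phi\|_X=1$ and $(a,u)=S_1(t)\mathcal J\Phi$. Then
\[
\langle S_1(t)G,\Phi\rangle_X=\langle G_1,w\rangle-\langle\br G_2,u\rangle.
\]
In case (II) the right side is $O(K\|w_z\|+K\|\N u\|)$. In case (I) with $G_2'=0$ it is $O(K\|(w,u_d)\|_{L^\infty})$. In both situations Lemma \ref{stat}, \eqref{S1} and Proposition \ref{p2} give the claim.

\emph{Step 2: horizontal momentum.} It remains to treat $G=(0,(V_0,0))$ with $\|V_0\|_{L^1\cap L^2}\les K$. Let $V$ solve $\br\dot V=\mu V_{zz}$ with $V(0)=V_0$. We correct $(V,0)$ so that it does not change the density. Put
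\[
j(z)=-\int_0^ze^{-k|z-y|}\,\br(y)\,i\xi\cdot V(y)\,dy,\qquad u^c=\frac j\br\,(-i\omega\sgn z,1).
\]
Then $j(0)=0$ and $j_z+k(\sgn z)j=-\br\,i\xi\cdot V$. Hence $u^c\in H^1$, and $u^{a}:=(V,0)+u^c$ satisfies $\dv(\br u^a)=0$. Young's inequality gives $\|j\|\les k^{1/2}\|V\|_{L^1}$ and $k\|j\|+\|j_z\|\les k\|V\|$. Since $|j(z)|\le|z|^{1/2}\|j_z\|$, we get
\[
\|u^c\|\les k^{1/2}\|V\|_{L^1},\qquad\|\N u^c\|\les k\|V\|.
\]
Inserting $\br\dot V=\mu V_{zz}$ in $\dot j$ and integrating by parts once, we also get
\[
\|\dot u^c\|\les k\|V_z\|+k^{1/2}|V_z(t,0)|.
\]

The difference $U^r=(a,u^r):=S(t)G-(0,u^a)$ solves \eqref{L} with the additional force
\[
-\br\dot u^c+\cL u^c-\mu k^2(V,0)+(\lambda+\mu)\N(i\xi\cdot V).
\]
The last three terms, paired with $u^r$, are $O(k\|V\|\|\N u^r\|)$. The energy estimate therefore gives $\frac d{dt}\|U^r\|_X^2\les k^2\|V\|^2+\|\dot u^c\|\|U^r\|_X$. By Lemma \ref{heat},
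\[
\|U^r(t)\|_X\les\|u^c(0)\|+k\|V\|_{L^2(0,t;L^2)}+\int_0^t\|\dot u^c\|\,d\tau\les K(k^{1/2}+kt^{1/4}).
\]
Thus $\|S(t)G\|_X\les K(\jt^{-1/4}+k^{1/2}+kt^{1/4})$. Use this at time $t/2$ and then apply Proposition \ref{p1}.
\end{proof}

\subsection{Capillary waves}
For $\chi\in H^3(\R)$ we use the solenoidal test function $\phi=(\phi_1,\phi_2):=(-\chi_z/k,\chi)$ and the bilinear pairing
\[
u\cdot\phi:=(i\omega\cdot u')\phi_1+u_d\phi_2 .
\]
Since $\int\N f\cdot\phi\,dz=0$ for $f\in H^1$, solutions of \eqref{L} satisfy
\[
\frac d{dt}\int\br u\cdot\phi=\int w\br_z\chi+\mu\int u\cdot(\pt_z^2-k^2)\phi.
\]
We have $\int w\br_z=-\sigma k^2\eta$ and $w=\kappa D^*Db+\kappa k^2a$. If $|\chi_z|+|\chi_{zz}|\les k$, two integrations by parts give $|\int w\br_z(\chi-\chi(0))|\les k\|b\|_\ul+k^2\|U\|_X$. For such $\chi$, therefore,
\begin{equation}\label{test}
\frac d{dt}\int\br u\cdot\phi=-\sigma k^2\chi(0)\eta+\mu\int u\cdot(\pt_z^2-k^2)\phi+O(k^{1/2}\cD(U)).
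\end{equation}

We take for $\phi$ a solution of the two-phase Stokes resolvent problem with a sharp interface (compare \cite{PS,Sa}). Let $k\le k_0$, where $k_0\in(0,1]$ is a small constant, and let
\begin{equation}\label{range}
|\arg\zeta|\le3\pi/4,\qquad\min(1,c_0/2)\,k^{3/2}\le|\zeta|\le2.
\end{equation}
Using principal square roots, put
\[
q_\pm=\Big(k^2+\frac{\rho_\pm\zeta}\mu\Big)^{1/2},\qquad
\gamma=2k\Big(\frac{q_+-k}{\rho_+}+\frac{q_--k}{\rho_-}\Big)^{-1}.
\]
Then $\re q_\pm\simeq|q_\pm|\simeq|\zeta|^{1/2}$ and
\begin{equation}\label{gam}
q_\pm-k=\sqrt{\rho_\pm\zeta/\mu}\,(1+O(k^{1/4})),\qquad
\gamma=\frac{2k\sqrt{\mu/\zeta}}{\rho_+^{-1/2}+\rho_-^{-1/2}}(1+O(k^{1/4}))=O(k^{1/4}).
\end{equation}
For $\pm z>0$ define
\[
\chi=e^{-k|z|}+\frac\gamma{\rho_\pm}\big(e^{-k|z|}-e^{-q_\pm|z|}\big),\qquad
p=\pm\frac\zeta k(\rho_\pm+\gamma)e^{-k|z|}.
\]
At $z=0\pm$ we find $\chi=1$, $\chi_z=\pm(\gamma(q_\pm-k)/\rho_\pm-k)$ and $\chi_{zz}=k^2-\gamma\zeta/\mu$. By the choice of $\gamma$, the values on the two sides agree, so $\chi\in H^3$. Direct differentiation gives
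\begin{equation}\label{stokes}
\mu(\pt_z^2-k^2)\phi=\zeta\rho_\pm\phi+(-kp,p_z)\quad(\pm z>0),\qquad
Z_\zeta:=p(0+)-p(0-)=\frac\zeta k(\rho_s+2\gamma).
\end{equation}
Since $|\gamma q_\pm|\les k$, we also have
\begin{equation}\label{phib}
\begin{gathered}
|\chi_z|+|\chi_{zz}|\les k,\qquad|\phi|\les1,\qquad|\phi_z|\les|\zeta|^{1/2},\qquad\|\N\phi\|\les|\zeta|^{1/4},\\
\|\phi-(\sgn z,1)e^{-k|z|}\|\les|\zeta|^{-1/4},\qquad |p|\les|\zeta|/k,\qquad\|p\|\les|\zeta|k^{-3/2}.
\end{gathered}
\end{equation}
Define the linear functional
\[
Y_\zeta(U):=\int\br u\cdot\phi\,dz-\int\frac{p\,a_\perp}\br\,dz+Z_\zeta\eta .
\]

\begin{lem}\label{lemY}
Let $\zeta,\zeta_1,\zeta_2$ satisfy \eqref{range}, with $|\zeta_1|\simeq|\zeta_2|$. Along solutions of \eqref{L},
\begin{equation}\label{Y1}
\big|\dot Y_\zeta-\zeta Y_\zeta+(\zeta Z_\zeta+\sigma k^2)\eta\big|\les\frac{|\zeta|}k\cD(U)+|\zeta|^2k^{-3/2}\|U\|_X.
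\end{equation}
For every $U\in X$,
\begin{equation}\label{Y2}
|Y_{\zeta_1}-Y_{\zeta_2}-(Z_{\zeta_1}-Z_{\zeta_2})\eta|\les\big(|\zeta_1|^{-1/4}+|\zeta_1|k^{-3/2}\big)\|U\|_X .
\end{equation}
If $G$ has size $K$, then $|Y_\zeta(G)|\les K(1+|\zeta|/k)$ in case {\rm(I)}, and $|Y_\zeta(G)|\les K(|\zeta|^{1/4}+|\zeta|/k)$ in case {\rm(II)}.
\end{lem}
\begin{proof}
By \eqref{stokes} and integration by parts on the two half-lines,
\[
\mu\int u\cdot(\pt_z^2-k^2)\phi=\zeta\int\rho_\pm u\cdot\phi-\int p\dv u-Z_\zeta u_d(0).
\]
On the right we replace $\rho_\pm$ by $\br$, $\dv u$ by $-\dot a_\perp/\br$, and $u_d(0)$ by $\dot\eta$. By $k\|u\|\le\|\N u\|$, \eqref{kin2} and \eqref{kin1}, each replacement costs $O(|\zeta|k^{-1}\|\N u\|)$. Since $k^{1/2}\les|\zeta|/k$, \eqref{test} becomes
\[
\dot Y_\zeta=-\sigma k^2\eta+\zeta\Big(Y_\zeta+\int\frac{p\,a_\perp}\br-Z_\zeta\eta\Big)+O\Big(\frac{|\zeta|}k\cD(U)\Big).
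\]
The bound on $\|p\|$ now gives \eqref{Y1}. Estimate \eqref{Y2} follows from the second line of \eqref{phib}.

In case (I) we use the pointwise bounds on $\phi$ and $p$. In case (II) we integrate by parts, and use the bound on $\|\N\phi\|$ and the fact that $p/\br$ has total variation $O(|\zeta|/k)$.
\end{proof}

The coefficient of $\eta$ in \eqref{Y1} nearly vanishes at
\[
\zeta_\pm:=\pm ic_0k^{3/2}-(1\pm i)\beta k^{7/4}.
\]
Indeed, \eqref{gam} and the definitions of $c_0$ and $\beta$ give
\begin{align*}
\rho_s\zeta_+^2+\sigma k^3&=-2i(1+i)c_0\rho_s\beta k^{13/4}+O(k^{7/2}),\\
2\gamma\zeta_+^2&=2i(1+i)c_0\rho_s\beta k^{13/4}+O(k^{7/2}),
\end{align*}
and the conjugate identities hold for $\zeta_-$. Writing $Y_\pm,Z_\pm$ for $Y_{\zeta_\pm},Z_{\zeta_\pm}$, we conclude that
\begin{equation}\label{disp}
\zeta_\pm Z_\pm+\sigma k^2=O(k^{5/2}),\qquad Z_+-Z_-=2i\sqrt{\sigma\rho_sk}\,(1+O(k^{1/4})).
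\end{equation}

\begin{prop}\label{p4}
Let $k\le k_0$, let $U\in X$, and let $G$ have size $K$.
\begin{enumerate}
\item[(a)] $k|\eta(S(t)U)|\les(e^{-\beta k^{7/4}t}+k^{1/8})\|U\|_X$.
\item[(b)] We have $|Y_\pm(G)|\les K$ and
\[
\eta(S(t)G)=\frac{e^{\zeta_+t}Y_+(G)-e^{\zeta_-t}Y_-(G)}{2i\sqrt{\sigma\rho_sk}}+O\big(Kk^{-7/8}\jt^{-1/4}e^{-ck^2t}\big).
\]
In case {\rm(II)} the first term may be absorbed into the error.
\item[(c)] $|\eta(S(t)G)|\les K\jt$ for all $t\ge0$, and $|\eta(S(t)G)|\les K(t^{1/3}+t^{-1/4}k^{-1/2})$ for $1\le t\le k^{-3/2}$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lemY}, \eqref{disp} and $k|\eta|\les\|U\|_X$, every solution $U(t)$ satisfies
\[
\dot Y_\pm=\zeta_\pm Y_\pm+O(k^{1/2}\cD(U)),\qquad
\eta=\frac{Y_+-Y_-}{2i\sqrt{\sigma\rho_sk}}+O(k^{-7/8}\|U\|_X).
\]
Hence
\begin{equation}\label{eta}
\Big|\eta(t)-\frac{e^{\zeta_+t}Y_+(0)-e^{\zeta_-t}Y_-(0)}{2i\sqrt{\sigma\rho_sk}}\Big|
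\les k^{-7/8}\|U(t)\|_X+\int_0^te^{-\beta k^{7/4}(t-\tau)}\cD(U(\tau))\,d\tau.
\end{equation}

(a) By \eqref{D2}, the right side of \eqref{eta} is $O(k^{-7/8}\|U(0)\|_X)$. By \eqref{phib}, $|Y_\pm(0)|\les k^{-1/2}\|U(0)\|_X$.

(b) Split the integral in \eqref{eta} at $t/2$. By Proposition \ref{p3} and \eqref{D2}, it is at most a constant times
\[
K\jt^{1/4}e^{-\beta k^{7/4}t/2}+k^{-7/8}\|S(t/2)G\|_X\les Kk^{-7/8}\jt^{-1/4}e^{-ck^2t}.
\]
Here we used $\jt^{1/2}e^{-\beta k^{7/4}t/4}\les k^{-7/8}$. Lemma \ref{lemY} gives $|Y_\pm(G)|\les K$, and $|Y_\pm(G)|\les Kk^{3/8}$ in case (II). In the latter case the first term is $O(Kk^{-1/8}e^{-\beta k^{7/4}t})$, which is bounded by the error term.

(c) The first bound follows from $|\eta(G)|\les K$ and $|\dot\eta|\les\|u\|\les K$. For the second, fix $T\in[1,k^{-3/2}]$ and take $\zeta_1=1/T$, $\zeta_2=2/T$. Then $|Z_{\zeta_1}-Z_{\zeta_2}|\simeq(kT)^{-1}$ and $|\zeta_jZ_{\zeta_j}+\sigma k^2|\les(kT^2)^{-1}$. Put $y=|Y_{\zeta_1}|+|Y_{\zeta_2}|$ and $\Lambda=T^{1/4}+T^{-1}k^{-3/2}$. Lemma \ref{lemY} gives
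\[
|\eta|\les kT(y+\Lambda\|U\|_X),\qquad
\dot y\les\frac{y+\Lambda\|U\|_X}T+\frac{\cD(U)}{kT},\qquad y(0)\les K\Big(1+\frac1{kT}\Big).
\]
By Gronwall's lemma on $[0,T]$ and Proposition \ref{p3},
\[
|\eta(T)|\les K\big(kT^{3/4}\Lambda+T^{1/4}\big)=K\big(kT+T^{-1/4}k^{-1/2}+T^{1/4}\big).
\]
Since $kT\le T^{1/3}$, the proof is complete.
\end{proof}

\section{Existence of the global solution}\label{glo}
In this section the sound speeds may vanish. We still have $\br_z\in H^s(\R)$ for all $s$, because $\br_z\in L^1\cap L^\infty$ and its derivatives are bounded multiples of $\br_z$.

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Step 1: local solutions.} For $\varsigma=\rho-\br$, system \eqref{NSK} reads
\begin{align*}
\pt_t\varsigma+\rho_0\dv u&=(\rho_0-\rho)\dv u-u\cdot\N\rho,\\
\pt_tu-\rho_0^{-1}\cL u-\kappa\N\Delta\varsigma&=(\rho^{-1}-\rho_0^{-1})\cL u-u\cdot\N u-\N(W'(\rho)-W'(\br)).
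\end{align*}
Consider the linear operator on the left, with a source in $L^2(0,T;H^N\times H^{N-1})$ and $T\le1$. Apply Lemma \ref{par} to $\pt^\alpha(\N\varsigma,u)$, $|\alpha|\le N$, and estimate $\|\varsigma\|$ from the first equation. This gives the maximal regularity estimate in
\[
C([0,T];H^{N+1}\times H^N)\cap L^2(0,T;H^{N+2}\times H^{N+1})\cap H^1(0,T;H^N\times H^{N-1}).
\]
The estimate is uniform along the segment joining $\rho_0$ to the constant $1$, for which the Fourier transform solves the problem. So the linear problem is solvable by the method of continuity.

On bounded sets of this space, $\|\rho-\rho_0\|_{L^\infty_tH^N}\les T^{1/2}$. The terms on the right without a factor $\rho-\rho_0$ are locally Lipschitz from $H^{N+1}\times H^N$ to $H^N\times H^{N-1}$. The contraction principle thus gives a unique local solution. Its existence time depends only on the norm of the data and on a compact subset of $J$ containing the range of $\rho_0$.

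\emph{Step 2: the energy.} The chemical potential $\Psi:=W'(\rho)-\kappa\Delta\rho$ equals $-\kappa(\dv v+g'(\rho)v_d)$. Hence $\frac d{dt}\frac\kappa2\|v\|^2=\int\Psi\pt_t\rho=\int\rho u\cdot\N\Psi$. Since $\rho(\pt_tu+u\cdot\N u+\N\Psi)=\cL u$, we get
\begin{equation}\label{en}
\frac12\frac d{dt}\int(\kappa|v|^2+\rho|u|^2)\,dx=\int\cL u\cdot u\,dx\le0 .
\end{equation}

\emph{Step 3: higher derivatives.} Suppose that $\rho$ takes values in $J_0$ and $\cE\le1$ on $[0,T]$. We have
\begin{align*}
\pt_tv+\rho\N\dv u&=-u\cdot\N v-\sum_j\pt_j\rho\,\N u_j-(\N\rho-\rho g'(\rho)e_d)\dv u,\\
\pt_tu-\rho^{-1}\cL u-\kappa\N\dv v&=-u\cdot\N u+\kappa\N(g'(\rho)v_d),\\
\pt_iv_j-\pt_jv_i&=g'(\rho)(v_j\delta_{id}-v_i\delta_{jd}).
\end{align*}
Let $\varphi\in C^\infty(J)$. Because $\N\rho=v+g(\rho)e_d$, a derivative of $\varphi(\rho)$ of order $l\ge1$ is a sum of bounded functions multiplied by products (possibly empty) of derivatives of $v$ of total order less than $l$. Thus $\varphi(\rho)$ and $\N\varphi(\rho)$ are uniformly bounded multipliers on $H^s$ for $|s|\le N$. It follows that the right sides of the first two equations are $O(\cE)$ in $H^{N-1}$, and that $\|\operatorname{curl}v\|_{H^N}\les\cE$.

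The commutator $[\pt^\alpha,\varphi(\rho)]$ is a sum of operators $\pt^{\alpha_1}(\pt_j\varphi(\rho))\pt^{\alpha_2}$ with $|\alpha_1|+|\alpha_2|=|\alpha|-1$. So it is bounded from $H^{N-2}$ to $H^{-1}$ for $|\alpha|\le N$. Applying Lemma \ref{par} to $\pt^\alpha(v,u)$ and summing, we obtain a functional $\mathcal F_N\simeq\cE^2$ with
\[
\dot{\mathcal F}_N+c\|(v,u)\|_{H^{N+1}}^2\le C\cE^2\le\frac c2\|(v,u)\|_{H^{N+1}}^2+C\|(v,u)\|^2 .
\]
Consequently,
\begin{equation}\label{hi}
\cE(t)^2\les e^{-ct}\cE(0)^2+\int_0^te^{-c(t-\tau)}\|(v,u)(\tau)\|^2d\tau.
\end{equation}
With \eqref{en}, this gives $\cE(t)\le C\cE(0)$.

\emph{Step 4: continuation.} If $\sup\rho(t)>\rho_+$, the supremum is attained, because $\rho-\br$ vanishes at infinity. At a maximum point $\N\rho=0$, so $|g(\rho)|=|v|\les\ve_0$. The same argument applies to the infimum. Since $g$ vanishes only at $\rho_\pm$, for small $\ve_0$ the density stays in a fixed compact subset of the interior of $J_0$. Both hypotheses of Step 3 therefore persist as long as the solution exists.

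Finally, $\|\pt_t\rho\|\les\cE$, so $\|\varsigma\|$ grows at most linearly. The identity $\N\varsigma=v+(g(\rho)-g(\br))e_d$ then bounds $\|\varsigma\|_{H^{N+1}}$ on bounded time intervals. By Step 1 the solution is global.
\end{proof}

\section{Time decay estimates}\label{dec}
We assume the hypotheses of Theorem \ref{thm2}. Then $\cE(0)\les\ve$, and so $\cE(t)\les\ve$ for all $t$.

\subsection{Flattening the interface}\label{flat}
At a point where $\rho=\br(0)$ we have $\pt_d\rho=\br_z(0)+v_d>0$. Thus every vertical line contains exactly one such point, $x_d=h(t,x')$, and
\begin{equation}\label{hx}
\N'h=-\frac{v'}{\br_z(0)+v_d}\Big|_{x_d=h}.
\end{equation}
As is customary for fronts and free boundaries \cite{Go,PS}, we shift the vertical variable by $h$. For a function $f$ put $\wt f(t,x',z)=f(t,x',z+h(t,x'))$, and define
\[
b=\wt\rho-\br,\qquad m=\wt\rho\,\wt u,\qquad a=b-h\br_z,\qquad U=(a,m/\br).
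\]
Since $b|_{z=0}=0$, this agrees with \eqref{split}. In these variables,
\begin{equation}\label{vb}
\wt v_d=b_z-g(\br+b)+g(\br)=Db+O(b^2),\qquad \wt v'=\N'b-(\br_z+b_z)\N'h=\N'a-b_z\N'h .
\end{equation}
The continuity equation becomes
\begin{equation}\label{mass}
\pt_ta+\dv m=\pt_zf,\qquad f:=b\,\pt_th+m'\cdot\N'h,
\end{equation}
and its restriction to $z=0$ gives
\begin{equation}\label{ht}
\pt_th=\frac{\dv m-m'_z\cdot\N'h}{\br_z+b_z}\Big|_{z=0}.
\end{equation}

We measure $U$ by the two quantities
\[
E(t):=\big\|\,\|\wh U(t,\xi)\|_X\big\|_{L^2_\xi},\qquad Q(t):=\big\|\,|\wh U(t,\xi)|_*\big\|_{L^2_\xi},
\]
where, in the notation of Section \ref{lin}, $|U|_*:=\min(k,1)|\eta|+\|b\|_\ul+\|u\|_\ul$. Note that $Q\les E\simeq\|(Db,\N'a,m)\|$.

\begin{lem}\label{equiv}
We have
\[
\|(b,m)\|_{H^5\cap W^{5,\infty}}+\|\N'h\|_{H^5\cap W^{5,\infty}}+\|\pt_th\|_{H^2\cap W^{2,\infty}}\les\cE,\qquad\|(v,u)\|\les E\les\cE.
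\]
\end{lem}
\begin{proof}
We use the embedding $H^N\subset H^6\cap W^{6,\infty}$ and the trace bound $\|\varphi(x',h(x'))\|_{L^2_{x'}}\les\|\varphi\|_{H^1}$. By \eqref{hx} and the chain rule, $\N'h$, $\wt v$ and $\wt u$ are $O(\cE)$ in $H^5\cap W^{5,\infty}$.

On each vertical line, $b=D^{-1}(\wt v_d+O(b^2))$. A continuity argument on intervals $[-R,R]$ gives $\|b\|_{L^\infty_z}\les\|\wt v_d\|_{L^\infty_z}$, and then $\|b\|_{L^2_z}\les\|\wt v_d\|_{L^2_z}$. The derivatives of $b$ are bounded inductively by \eqref{vb}, and those of $\pt_th$ by \eqref{ht}. The last two inequalities follow from \eqref{vb} and $\|(b,b_z)\|\les\|Db\|$.
\end{proof}

\begin{lem}\label{nonl}
For almost every $\xi$,
\begin{equation}\label{duh}
\wh U(t)=S(t)\wh U(0)+\int_0^tS(t-\tau)\wh G(\tau)\,d\tau,
\end{equation}
where $\big\|\|\wh G\|_X\big\|_{L^2_\xi}\les\cE^2$. For $k\le1$, the datum $\wh U(0)$ is of type {\rm(I)} with size $C\ve$, and $\wh G(t)$ is of type {\rm(II)} with size
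\[
\cN(t):=C\cE(t)^{9/5}Q(t)^{1/5}.
\]
\end{lem}
\begin{proof}
\emph{Step 1: the data.} Let $h_0=h(0,\cdot)$. From $\br(h_0)-\br(0)=-(\rho_0-\br)(x',h_0)$ we get $|h_0(x')|\les\sup_z|(\rho_0-\br)(x',z)|$. Hence $\|h_0\|_{L^1\cap L^\infty}\les\ve$. Moreover,
\[
a(0,x',z)=(\rho_0-\br)(x',z+h_0)+\br(z+h_0)-\br(z)-h_0\br_z(z).
\]
Thus $a(0)$ is $O(\ve)$ in $L^1_{x'}W^{2,1}_z$, and $m(0)$ is $O(\ve)$ in $L^1_{x'}W_z^{1,1}$. This proves the assertion about $\wh U(0)$. With Lemma \ref{equiv}, it also shows that $h\in L^\infty_{\rm loc}([0,\infty);L^2)$ and $U\in L^\infty_{\rm loc}([0,\infty);H^3\times H^2)$.

\emph{Step 2: the equation.} Write the momentum equation as $\pt_t(\rho u)=\dv\Sigma$, with
\[
\Sigma=-\rho u\otimes u+\mu(\N u+{}^t\N u)+\lambda\dv u\,\mathrm{Id}+\mathcal K(\rho)-(P(\rho)-P(\rho_\pm))\mathrm{Id}.
\]
Since $h$ does not depend on $z$, the shifted equation is $\pt_tm=\dv\Xi$, where
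\[
\Xi_{ij}=\wt\Sigma_{ij}+\delta_{jd}\Big(m_i\pt_th-\sum_{l<d}\wt\Sigma_{il}\pt_lh\Big).
\]
The tensor $\Xi$ is a smooth function of $z$ and of
\[
B=(b,\N b,\N^2b,m,\N m),\qquad I=(\N'h,\N'^2h,\pt_th).
\]
For small $(B,I)$ its derivatives are bounded uniformly in $z$. Because $P(\rho_-)=P(\rho_+)$, the function $\Xi(z,0,I)$ and its derivatives are $O(e^{-c|z|})$.

Expand $\Xi$ to first order at $(B,I)=0$, and call the remainder $F$. The zeroth order term is divergence free, since $\br$ is stationary. The linear part of the shifted chemical potential $\wt\Psi$ is
\[
(W''(\br)-\kappa\Delta)b+\kappa\br_z\Delta'h=(W''(\br)-\kappa\Delta)a .
\]
Hence
\[
\pt_tm=\cL(m/\br)-\br\N(W''(\br)-\kappa\Delta)a+\dv F.
\]
Together with \eqref{mass}, this gives \eqref{duh} with $G=(\pt_zf,\br^{-1}\dv F)$.

\emph{Step 3: the source.} Put $\mathbf B=\sum_{j\le3}|\N^j(b,m)|$ and $\mathbf I=\sum_{j\le2}|\N'^j(\N'h,\pt_th)|$. Taylor's formula, applied separately to $F(z,B,I)-F(z,0,I)$ and to $F(z,0,I)$, gives
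\[
\sum_{j\le2}|\N^jf|+|F|+|\N F|\les\mathbf B^2+\mathbf B\mathbf I+e^{-c|z|}\mathbf I^2.
\]
By Lemma \ref{equiv}, the right side is $O(\cE^2)$ in $L^2$. Taking its norm in $L^2_zL^1_{x'}$ instead, we find
\[
\sup_\xi\big(\|\wh f\|_{H^2_z}+\|\wh F\|_{H^1_z}\big)\les\cE\Big(\sup_z\|\mathbf B(\cdot,z)\|_{L^2_{x'}}+\|\mathbf I\|_{L^2_{x'}}\Big).
\]
On every slab $\R^n\times(y,y+1)$, the pair $(b,m)$ is $O(Q)$ in $L^2$ and $O(\cE)$ in $H^5$. Interpolation in $H^4$ and the trace theorem give $\sup_z\|\mathbf B(\cdot,z)\|_{L^2_{x'}}\les Q^{1/5}\cE^{4/5}$. By \eqref{ht}, the same bound holds for $\|\pt_th\|_{H^2}$. Finally, $\|\min(k,1)\wh h\|\les Q$ by Lemma \ref{lemD}, so $\|\N'h\|_{H^2}\les Q^{1/2}\cE^{1/2}\les Q^{1/5}\cE^{4/5}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
\emph{Step 1: the energy norm.} Let $k\le k_0$ and let $G$ have size $K$. Apply \eqref{ul} and Proposition \ref{p4}(a), at time $t/2$, to $S(t/2)G$. With Proposition \ref{p3} we get
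\[
|S(t)G|_*\les K\jt^{-1/4}e^{-ck^2t}\big(e^{-\beta k^{7/4}t/2}+k^{1/8}+\jt^{-1/8}\big).
\]
The norm of the right side in $L^2(\{k\le k_0\})$ is at most
\[
CK\jt^{-1/4}\big(\jt^{-2n/7}+\jt^{-n/4-1/16}\big)\les K\jt^{-d/4-1/28}.
\]
Similarly, Proposition \ref{p3} gives $O(K\jt^{-d/4})$ for the norm of $X$. For $k>k_0$ we use Proposition \ref{p1}. By Lemma \ref{nonl},
\[
E(t)\les\ve\jt^{-d/4}+\int_0^t\langle t-\tau\rangle^{-d/4}\cN(\tau)\,d\tau+\int_0^te^{-c(t-\tau)}\cE(\tau)^2d\tau,
\]
and $Q$ satisfies the same inequality with $d/4+1/28$ in place of $d/4$. Define the continuous function
\[
\mathcal M(T)=\sup_{t\le T}\big(\jt^{d/4}\cE(t)+\jt^{d/4+1/28}Q(t)\big).
\]
For $t\le T$ we have $\cN(t)\les\mathcal M(T)^2\jt^{-d/2-1/140}$, which is integrable for every $d\ge2$. Also $d/4+1/28\le d/2$. By \eqref{conv}, \eqref{hi} and Lemma \ref{equiv}, we obtain $\mathcal M\les\ve+\mathcal M^2$. Hence $\mathcal M\les\ve$ for all $T$. This proves \eqref{dec1}, and it gives
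\begin{equation}\label{Nd}
\cN(t)\les\ve^2\jt^{-d/2-1/140}.
\end{equation}

\emph{Step 2: the height.} By Proposition \ref{p4}(b),
\[
|\eta(S(t)G)|\les K\big(k^{-1/2}e^{-\beta k^{7/4}t}+k^{-7/8}\jt^{-1/4}e^{-ck^2t}\big).
\]
The integral of the right side over $\{k\le k_0\}$ is at most
\[
CK\big(\jt^{-\frac47(n-\frac12)}+\jt^{-\frac n2+\frac3{16}}\big)\les K\jt^{-\alpha_d}.
\]
By \eqref{duh}, \eqref{Nd} and \eqref{conv}, $\|\eta(\wh U(t))\|_{L^1(\{k\le k_0\})}\les\ve\jt^{-\alpha_d}$. Lemmas \ref{lemD} and \ref{equiv} give
\begin{equation}\label{heta}
\|\wh h-\eta(\wh U)\|_{L^2_\xi}+\|\wh h\|_{L^2(\{k>k_0\})}\les\cE(t)\les\ve\jt^{-d/4}.
\end{equation}
A smooth frequency cutoff shows that $\|h\|_{L^\infty}\les\|\wh h\|_{L^1(\{k\le k_0\})}+\|\N'h\|_{L^\infty}$. With \eqref{dec1}, this proves \eqref{dec2}.

\emph{Step 3: the lower bound.} Fix $\chi_1\in C_c^\infty(\R)$ with $\chi_1(y)=y$ near $0$. Let $R=\Lambda\sqrt t$ with $\Lambda,t\ge1$, and let $k\le1/R$. Take $\chi(z)=-kR\chi_1(z/R)$ in \eqref{test}. Then $\chi(0)=0$, $\|\phi\|\les R^{1/2}$ and $\|\N\phi\|\les R^{-1/2}$. Including the source $\dv F$, we obtain
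\[
\Big|\int\wh m(t)\cdot\phi\,dz-\int\wh m(0)\cdot\phi\,dz\Big|\les R^{-1/2}\int_0^t\big(\cD(\wh U(\tau))+\cN(\tau)\big)d\tau\les\ve\Lambda^{-1/2}.
\]
The last inequality follows from \eqref{duh}, Proposition \ref{p3} and \eqref{Nd}. By dominated convergence,
\[
\int\wh m(0)\cdot\phi\,dz=(2\pi)^{-n/2}i\omega\cdot M'+o(1)\qquad(R\to\infty),
\]
uniformly for $k\le1/R$. Suppose $M'\ne0$, and fix $\Lambda$ large. Then $R^{1/2}\|\wh m(t,\xi)\|\ge c|M'|$ whenever $k\le1/R$ and $|\omega\cdot M'|\ge|M'|/2$. Integrating in $\xi$ gives $\|m(t)\|\ge c|M'|R^{-d/2}$, which is \eqref{low}.\qed

\section{Asymptotic behavior of solutions}\label{asym}

\begin{proof}[Proof of Theorem \ref{thm3}]
\emph{Step 1: the amplitude.} Take $\zeta=\zeta_\pm$ and let $k\to0$. By \eqref{gam},
\[
\phi_1(0)=1-\frac{\gamma(q_+-k)}{k\rho_+}\longrightarrow1-\frac{2\rho_+^{-1/2}}{\rho_+^{-1/2}+\rho_-^{-1/2}}=\theta .
\]
By \eqref{phib}, $\phi(z)\to(\theta,1)$ pointwise and boundedly. The last two terms in the definition of $Y_\pm(\wh U(0))$ are $O(\ve k^{1/2})$. Since $m(0)\in L^1(\R^d)$ has integral $M$, dominated convergence gives
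\[
Y_\pm(\wh U(0,\xi))=(2\pi)^{-n/2}(M_d+i\theta\,\omega\cdot M')+o(1)\qquad(k\to0),
\]
uniformly in $\omega$. By Proposition \ref{p4}(b) and \eqref{prof}, for $k\le k_0$,
\begin{equation}\label{err}
|\eta(S(t)\wh U(0))-\wh h_*(t)|\les\delta(k)k^{-1/2}e^{-\beta k^{7/4}t}+r(t,k),\qquad r(t,k):=k^{-7/8}\jt^{-1/4}e^{-ck^2t},
\end{equation}
where $\delta$ is bounded and $\delta(k)\to0$ as $k\to0$. The same proposition gives
\begin{equation}\label{err2}
|\eta(S(t)\wh G(\tau))|\les\cN(\tau)\,r(t,k).
\end{equation}

\emph{Step 2: the errors.} The part of $\wh h_*$ with $k>k_0$ is exponentially small. By \eqref{heta}, it therefore suffices to estimate $\eta(\wh U)-\wh h_*$ in $L^2(\{k\le k_0\})$.

Let $d=3$. The first term on the right of \eqref{err} has norm $o(t^{-2/7})$, and $r$ has norm $O(\jt^{-5/16})$. By \eqref{err2}, \eqref{Nd} and \eqref{conv}, the integral in \eqref{duh} contributes $O(t^{-5/16})$. Since $5/16>2/7$, we get $\|h-h_*\|=o(t^{-2/7})$.

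Let $d=2$ and $t\ge1$. On $\{k\ge t^{-2/3}\}$, the first term on the right of \eqref{err} has norm $o(\sqrt{\log t})$, and $r$ has norm $O(1)$. On $\{k\le t^{-2/3}\}$, the function $\wh h_*=O(kt)$ has norm $O(1)$. For the other terms on this set we use Proposition \ref{p4}(c) and
\[
\int_0^{t^{-2/3}}\min\big(t,\,t^{1/3}+t^{-1/4}k^{-1/2}\big)^2dk\les1,
\]
which follows by splitting at $k=t^{-2}$. Thus $\eta(S(t)\wh U(0))-\wh h_*(t)$ has norm $o(\sqrt{\log t})$. Likewise $\eta(S(t)\wh G(\tau))$ has norm $O(\cN(\tau))$, and by Proposition \ref{p4}(c) this also holds for $t\le1$. Since $\cN$ is integrable, $\|h-h_*\|=o(\sqrt{\log t})$.

In both dimensions, Taylor's formula gives
\[
\|\rho-\br+h\br_z\|_{L^2(\R^d)}\les\|b\|+\|h\|_{L^\infty}\|h\|_{L^2}.
\]
The bound for the density in \eqref{asy} now follows from \eqref{dec1}, \eqref{dec2} and the size of $\|h_*\|$, which we compute next.

\emph{Step 3: the norm of the profile.} The substitution $k=t^{-4/7}y$ gives
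\[
\|h_*(t)\|^2=\frac{t^{-4(n-1)/7}}{(2\pi)^n\sigma\rho_s}\int_{S^{n-1}}\big(M_d^2+\theta^2(M'\cdot\omega)^2\big)d\omega\cdot I_n(t),
\]
where
\[
I_n(t)=\int_0^\infty y^{n-2}e^{-2\beta y^{7/4}}\sin^2\big(c_0t^{1/7}y^{3/2}-\beta y^{7/4}\big)dy.
\]
By the Riemann--Lebesgue lemma, $I_2(t)\to\frac12\Gamma(11/7)(2\beta)^{-4/7}$. In $I_1(t)$, the ranges $y<t^{-2/21}$ and $y>1$ contribute $O(1)$. On the remaining range, an integration by parts shows that $\sin^2$ may be replaced by $1/2$ with an error $O(1)$. Hence $I_1(t)=\frac1{21}\log t+O(1)$. This completes the proof of \eqref{asy}. Since $\|\br_z\|^2=\sigma/\kappa$, we also obtain \eqref{lim2} and \eqref{lim3}.
\end{proof}

\section{Appendix: A heat equation estimate}
\begin{lem}\label{heat}
Assume $P'(\rho_\pm)>0$. Let $V$ solve $\br\dot V=\mu V_{zz}$ on $\R$, with $\|V(0)\|_{L^1\cap L^2}\le K$. Then
\[
\|V(t)\|_{L^1}+\jt^{1/4}\|V(t)\|+t^{3/4}\|V_z(t)\|+\int_0^\infty|V_z(\tau,0)|\,d\tau\les K.
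\]
\end{lem}
\begin{proof}
The semigroup is self-adjoint and Markovian on $L^2(\br\,dz)$, so it is bounded on $L^1$. By Nash's inequality, its norms from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$ are $O(t^{-1/4})$. With the spectral theorem, this gives the first three bounds and $\|\dot V(t)\|_{L^\infty}\les Kt^{-3/2}$. For $t\le1$ we have $|V_z(t,0)|\les\|V_z\|^{1/2}\|V_{zz}\|^{1/2}\les Kt^{-3/4}$, which is integrable.

For $t\ge1$ and $y>0$ put
\[
\Theta(t,y)=V\big(t,y\sqrt{\mu/\rho_+}\big)-V\big(t,-y\sqrt{\mu/\rho_-}\big).
\]
Then $\Theta(t,0)=0$ and $\Theta_y(t,0)=\sqrt\mu\,(\rho_+^{-1/2}+\rho_-^{-1/2})V_z(t,0)$. Since $\br-\rho_\pm$ is integrable on $\{\pm z>0\}$,
\[
\|(\pt_t-\pt_y^2)\Theta\|_{L^1(0,\infty)}\les\|\dot V\|_{L^\infty}\les Kt^{-3/2}.
\]
The boundary derivative of the Dirichlet heat kernel with source at $y$ is $(4\pi)^{-1/2}yt^{-3/2}e^{-y^2/4t}$. It is positive and has integral $1$ over $t>0$. Duhamel's formula therefore gives
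\[
\int_1^\infty|\Theta_y(t,0)|\,dt\le\|\Theta(1)\|_{L^1}+\int_1^\infty\|(\pt_t-\pt_y^2)\Theta\|_{L^1}\,dt\les K.\qedhere
\]
\end{proof}

\end{document}
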